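# How wide a Bayesian neural network must be to behave like a kernel in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** At infinite width, the posterior mean of a Bayesian neural network is kernel ridge regression with a rotationally invariant kernel. In high dimensions it can therefore only learn low-degree polynomials. We determine the width at which this description becomes valid, and what replaces it below that width. For two-layer ReLU networks with the standard Gaussian prior, $m$ neurons and $n$ samples of effective dimension $d$, the transition occurs at $md\asymp n^2$. On this scale, for arbitrary labels and a broad class of input distributions, the posterior mean asymptotically solves an explicit convex program. The program fits the sum of a kernel function and a ReLU network, and penalizes the variation norm of the network with weight exactly $\sqrt{md}$. On the sphere we deduce the limiting risk for every square-integrable ground truth, and the sharp constant in the critical width. For $n\log n\ll m\ll n^2/d$ the polynomial approximation barrier disappears: multi-index ground truths of any degree are recovered without bias as soon as $n\gg d$.

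## 1 Introduction

Much of the theory of overparameterized neural networks replaces the network by the kernel that describes its infinite-width limit. In high dimensions this leads to a pessimistic prediction. Ghorbani et al. [7] proved that, for polynomially many samples on the sphere, inner product kernels fit only a low-degree polynomial. Donhauser, Wu and Yang [5] showed that this *polynomial approximation barrier* holds for general covariances and for the common rotationally invariant kernels, including those of fully-connected networks.

For the networks themselves, existing results point in two directions. If the data are fixed and the width tends to infinity, the posterior of a Bayesian network converges to a Gaussian process posterior [9, 17, 25], so its mean is subject to the barrier. In contrast, two-layer networks fitted under a variation norm constraint adapt to low-dimensional structure at any large width [1]. Both procedures treat all directions equally. The first result does not say how the width must grow with the sample size, and the second does not concern the posterior. This paper addresses the following question.

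> *At which width does a Bayesian neural network inherit the polynomial approximation barrier of its kernel, and what does it learn below that width?*

We study two-layer ReLU networks with $m\gg n\log n$ neurons, where $n$ is superlinear and at most polynomial in the effective dimension $d$. The answer is governed by the ratio
$$\gamma=\sqrt{md}/n .$$

- If $\gamma$ exceeds an explicit threshold of constant order, the posterior mean is asymptotically kernel ridge regression.
- Whenever $\gamma$ is bounded away from zero, the posterior mean is asymptotically a hybrid of kernel ridge regression and a variation norm estimator. On the sphere, the barrier breaks exactly at the threshold.
- If $\gamma\to0$, the bias vanishes for multi-index ground truths, while the noise is still fitted as the kernel would fit it.

Thus the kernel description requires a number of parameters that is quadratic in the sample size.

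Section 2 introduces the setting and reviews prior work. Section 3 contains the main results, and Section 4 illustrates them. All proofs are in the appendices.

## 2 Problem setting

We observe i.i.d. inputs $x_1,\dots,x_n\sim\mu$ in $\mathbb R^D$ with $|x_i|^2=d$, and labels $y\in\mathbb R^n$. The inputs form the rows of $X$. We write $f(X)=(f(x_i))_{i\le n}$ and $\|f\|_X^2=|f(X)|^2/n$. The norms $\|\cdot\|_{L^p}$ and the inner product $\langle\cdot,\cdot\rangle$ refer to $\mu$, and $\|\cdot\|$ is the operator norm. The letters $c,C$ denote positive constants independent of $d,D,n,m$.

### 2.1 Bayesian networks and two convex estimators

Consider the network
$$f(x)=\frac1{\sqrt m}\sum_{j=1}^m a_j\,(w_j\cdot x+b_j)_+$$
with independent priors $a_j,b_j\sim N(0,1)$ and $w_j\sim N(0,I_D/d)$. The likelihood is proportional to $\exp(-|y-f(X)|^2/2\tau)$. Our object of study is the posterior mean
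$$\bar f(x)=\mathbb E[f(x)\mid X,y].$$
The labels need not be generated by this model.

Expand $(z+b)_+=\sum_p c_p(b)H_p(z)$ in orthonormal Hermite polynomials. The prior covariance of $f$ is
$$K(x,x')=\sum_{p\ge0}\kappa_p R(x,x')^p,\qquad R(x,x')=\frac{x\cdot x'}d,\qquad \kappa_p=\mathbb E\,c_p(b)^2 .$$
We have $K(x,x)=1$. All $\kappa_p$ are positive, since for $p\ge2$ the coefficient $c_p(b)$ is a nonzero multiple of $H_{p-2}(b)e^{-b^2/2}$. Let $\mathcal H$ be the reproducing kernel Hilbert space (RKHS) of $K$, and let $\mathbf K$ be the kernel matrix. Kernel ridge regression with labels $v$ is
$$g_v=K(\cdot,X)(\mathbf K+\tau I)^{-1}v .$$

For $|u|=1$ and $\beta\in\mathbb R$, let $\sigma_{u,\beta}(x)=(u\cdot x+\beta)_+-\beta_+$. The *variation norm* $\|h\|_{\mathcal V}$ is the least total variation of a signed measure $\nu$ with $h=\int\sigma_{u,\beta}\,d\nu$ on the sphere. Up to an additive constant in $h$, it is the weight decay cost of representing $h$ with unpenalized biases [1, 18]. We define the *hybrid estimator* as $\hat g+\hat h$, where $(\hat g,\hat h)$ minimizes
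$$\mathcal L(g,h)=\frac1{2\tau}|y-g(X)-h(X)|^2+\frac12\|g\|_{\mathcal H}^2+\sqrt{md}\,\|h\|_{\mathcal V}.\tag{1}$$
Minimizers exist because it suffices to consider $|\beta|\le\sqrt d$.

### 2.2 Prior work on the kernel limit

Kernel regression itself is now well understood in polynomial regimes. See [7, 14, 15] for precise risk formulas and [10, 21] for anisotropic inputs. For networks *linearized* at initialization, Montanari and Zhong [16] show that the kernel approximation is accurate once $md$ exceeds $n$ by logarithmic factors.

The rigorous limit theorems for posteriors of nonlinear networks in [9, 25] keep the data set fixed. With growing data, there are exact results for linear networks [8], and reductions to generalized linear models when the teacher is drawn from the prior [3].

The closest work is non-rigorous and comes from statistical physics. Kernel renormalization theory [13, 19] describes networks with $m\asymp n$ through a rescaled kernel. Seroussi, Naveh and Ringel [23] derive self-consistent equations for adapted kernels. Rubin, Seroussi and Ringel [22] predict, for particular teachers, a transition to feature learning whose control parameter is proportional to $n^2/(md)$. Van Meegen and Sompolinsky [26] predict that, under a different prior scaling, a few outlying ReLU neurons carry the learned features.

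The scale and the mechanism in our theorems agree with these last two predictions. We are not aware of an earlier proof of the threshold, or of the characterization (1).

### 2.3 Our problem setting

All limits are taken as $d\to\infty$.

**Network.**

- **(A.1)** *Overparameterization:* $m/(n\log n)\to\infty$.
- **(A.2)** *Likelihood:* $n^{-C}\le\tau\le C$.

Assumption (A.2) includes posteriors that interpolate the labels to any polynomial accuracy.

**Data distribution and scaling.**

- **(B.1)** *Concentration:* $\mathbb Ex=0$, $|x|^2=d$, and $\mathbb P(|F(x)-\mathbb EF(x)|>t)\le2e^{-ct^2}$ for every 1-Lipschitz $F$.
- **(B.2)** *Polynomial moments:* $\|q\|_{L^4}\le C_p\|q\|_{L^2}$ for every $p$ and every polynomial $q$ of degree at most $p$.
- **(B.3)** *High-dimensional regime:* $n/d\to\infty$ and $n\le d^C$.

The ambient dimension $D$ is arbitrary. In particular, (B.1) and (B.2) hold for $x=\sqrt d\,z/|z|$ with $z\sim N(0,\Sigma)$, for any covariance with $\operatorname{tr}\Sigma/\|\Sigma\|=d$ (Appendix C.4). So $d$ plays the role of the effective dimension in [5].

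Theorems 2 and 3 also use a model for the labels.

- **(B.4)** *Ground truth:* $y_i=f^\star(x_i)+\varepsilon_i$, where $\|f^\star\|_{L^2}\le C$ and the $\varepsilon_i\sim N(0,\sigma_\varepsilon^2)$ are independent of each other and of $X$, with $0\le\sigma_\varepsilon\le C$.

## 3 Main results

Section 3.1 treats widths $m\gtrsim n^2/d$, and Section 3.2 treats smaller widths.

### 3.1 The posterior mean for $md\gtrsim n^2$

**Theorem 1 (Kernel plus sparse network).** *Assume (A.1)–(A.2), (B.1)–(B.3) and $\gamma\ge c$. There is a sequence $\delta_d\to0$ such that the following holds with probability tending to one over $X$. For all labels with $|y|^2\le Cn$ and every minimizer of (1),*
$$\|\bar f-\hat g-\hat h\|_{L^2}\le\delta_d .$$

The theorem assumes nothing about the labels beyond their norm. The width enters only through the coefficient $\sqrt{md}$, so increasing the width raises the price of learning a feature. Once the price is high enough, no feature is learned.

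**Corollary 1 (Kernel regime).** *In the setting of Theorem 1, let $\alpha=(\mathbf K+\tau I)^{-1}y$. If*
$$\sqrt{md}\ \ge\ \sup_{u,\beta}\Big|\sum_i\alpha_i\sigma_{u,\beta}(x_i)\Big|,$$
*then $\|\bar f-g_y\|_{L^2}\le\delta_d$. The right-hand side is at most $Cn$.*

**Proof sketch.** Suppose we want to create the function $s\,\sigma_{u,\beta}$ by moving one hidden weight a distance $\theta$. The output weight must be $\sqrt m\,s/\theta$, so the negative log prior increases by
$$\frac{ms^2}{2\theta^2}+\frac{d\theta^2}2 .$$
The minimum over $\theta$ is $\sqrt{md}\,s$. Planting a few such neurons shows that the posterior can attain the value of (1).

The main work is to exclude every cheaper mechanism, in particular small coordinated movements of many neurons. By exchangeability, $\bar f$ is an expectation over one neuron, whose hidden parameters have relative entropy $O(n/m)$ with respect to the prior. We couple this neuron to a prior sample by optimal transport. The prior sample contributes an RKHS function. Concentration of the inputs shows that small displacements contribute only an affine function, and that larger displacements contribute a mixture of ReLU neurons at no less than the price above. Hence $\bar f$ nearly minimizes (1), and strong convexity identifies it.

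On the sphere the program can be solved. Let $\mathcal P_{\le k}$ be the polynomials of degree at most $k$, let $P_{>k}$ be the projection onto their orthogonal complement, and set
$$\kappa_{>k}=\sum_{p>k}\kappa_p,\qquad \operatorname{cor}(e)=\sup_{u,\beta}|\langle e,\sigma_{u,\beta}\rangle| .$$
For $t>0$, let $e_t$ be the $L^2$ projection of $f^\star$ onto the closed convex set
$$\{e:\ e\perp\mathcal P_{\le k},\ \operatorname{cor}(e)\le t\}.$$

**Theorem 2 (Exact risk).** *Let $\mu$ be uniform on the sphere of radius $\sqrt d$ in $\mathbb R^d$. Let $d^{k+\epsilon}\le n\le d^{k+1-\epsilon}$ for a fixed integer $k\ge1$ and a fixed $\epsilon>0$. Assume (A.1)–(A.2), (B.4) and $\gamma\ge c$. Then, in probability,*
$$\|f^\star-\bar f-e_t\|_{L^2}\to0,\qquad t=(\tau+\kappa_{>k})\frac{\sqrt{md}}n .$$
*Let $t_*=\operatorname{cor}(P_{>k}f^\star)$. If $t\ge t_*$, then $e_t=P_{>k}f^\star$. If $t<t_*$, then*
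$$\|e_t\|_{L^2}^2\le\|P_{>k}f^\star\|_{L^2}^2-(t_*-t)^2 .$$

When $t_*$ is bounded away from zero, the critical width is therefore
$$m_*=\frac{n^2}d\left(\frac{\operatorname{cor}(P_{>k}f^\star)}{\tau+\kappa_{>k}}\right)^2.$$
For $m\ge m_*$ the network learns exactly the best polynomial of degree $k$. At any fixed fraction of $m_*$ below one, it does strictly better than every such polynomial.

### 3.2 Vanishing bias for $md\ll n^2$

As $\gamma\to0$, the penalty in (1) becomes negligible for any network of bounded variation norm. The next theorem shows that such networks are indeed learned, at every width allowed by (A.1).

**Theorem 3 (No barrier below the critical width).** *Assume (A.1)–(A.2) and (B.1)–(B.4). Suppose that $f^\star=g^\star+h^\star+r^\star$ with*
$$\|g^\star\|_{\mathcal H}=o(\sqrt n),\qquad \|h^\star\|_{\mathcal V}=o\big(\min\{1/\gamma,\ (n/d)^{1/4}\}\big),\qquad\|r^\star\|_{L^2}=o(1).$$
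*Then $\|\bar f-f^\star-g_\varepsilon\|_{L^1}\to0$ in probability.*

Here $g_\varepsilon$ is kernel ridge regression applied to the noise alone. The network thus keeps the variance term of its kernel and loses the bias term. It is consistent in $L^1$ for noiseless labels. For the inputs and sample sizes of Theorem 2 it is also consistent for noisy labels, because then $\|g_\varepsilon\|_{L^2}\to0$.

### 3.3 Discussion of theoretical results

| Model | Regime | Predictor | Reference |
|---|---|---|---|
| Bayesian network | $n,d$ fixed, $m\to\infty$ | kernel | [9, 25] |
| Linearized network | $md\gg n$ up to logarithms | kernel | [16] |
| Bayesian network | $md\ge Cn^2$ | kernel | Corollary 1 |
| Bayesian network | $md\asymp n^2$ | hybrid estimator (1) | Theorems 1, 2 |
| Bayesian network | $n\log n\ll m\ll n^2/d$ | $f^\star+g_\varepsilon$ for structured $f^\star$ | Theorem 3 |

**Width.** Under the prior, the finite-width kernel matrix already dominates $(1-o(1))\mathbf K$ when $m\gg n$ (Lemma 3), so the network can imitate its kernel. However, the likelihood can favor events of prior probability $e^{-\Theta(n)}$. Such an event can contain a learned feature when $\sqrt{md}\lesssim n$.

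**Rotational invariance.** The prior is rotationally invariant, and its covariance is $K$ at every width. The escape from the barrier comes entirely from its non-Gaussian tails, and needs no knowledge of the relevant directions.

**Degree.** On the sphere, the kernel needs order $d^p$ samples to learn a component of degree $p$. For a multi-index component, the network needs only order $\sqrt{md}$, whatever the fixed degree $p$.

## 4 Examples

**A single neuron.** In Theorem 2, let $f^\star=\sigma_{u,\beta}$, where $\beta$ maximizes $v=\|P_{>k}\sigma_{u,\beta}\|_{L^2}^2$. Cauchy–Schwarz gives $t_*=v$. For $t<v$, the projection of $P_{>k}f^\star$ onto the half-space $\langle e,P_{>k}f^\star\rangle\le t$ satisfies all the constraints, so $e_t=(t/v)P_{>k}f^\star$. Hence
$$\|\bar f-f^\star\|_{L^2}^2=\min\Big\{v,\ \frac{(\tau+\kappa_{>k})^2}v\cdot\frac{md}{n^2}\Big\}+o_{\mathbb P}(1).$$
The risk grows linearly in the width until it reaches the barrier, and is constant afterwards.

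**Multi-index functions.** Let $f^\star(x)=\varphi(Ux)$, where $U$ has a fixed number of orthonormal rows and $\varphi$ is a fixed continuous function of polynomial growth. This includes the monomials $2x_{(1)}^2$ and $2x_{(1)}^3$ used to illustrate the barrier in [5].

By (B.1), $Ux$ is uniformly sub-Gaussian. Approximate $\varphi$ by a smooth compactly supported function, write that function as an integral of cosines, and make each cosine constant outside a long interval. This approximates $f^\star$ in $L^2$, to any fixed accuracy, by a constant plus a function of bounded variation norm. Theorem 3 therefore applies whenever $\gamma\to0$.

## 5 Conclusion and future work

An overparameterized Bayesian ReLU network is a kernel method once $md$ exceeds a constant multiple of $n^2$. On this scale it combines kernel regression with a sparse network, and below this scale it overcomes the polynomial approximation barrier.

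**Future work.** Our results concern one hidden layer and the exact posterior mean, and say nothing about the time needed to sample from the posterior. For $md\ll n^2$ we treat structured ground truths and obtain convergence in $L^1$. An $L^2$ characterization for arbitrary ground truths in that range remains open, as does the extension to deeper networks.

## A Proof of Theorem 1

We write $\lambda=\sqrt{md}$. We freely use symmetrization, contraction, Gaussian concentration and the basic properties of relative entropy [2, 4, 12]. We also use Gaussian hypercontractivity [6]: a polynomial of degree $j$ in Gaussian variables has $L^4$ norm at most $3^{j/2}$ times its $L^2$ norm.

The following three lemmas are proved in Appendix C. For $S\subset[n]$, let $X_S$ be the submatrix with rows in $S$.

**Lemma 1.** *There is a constant $p_0$ such that, with probability tending to one:*

*(a) For all $p\ge p_0$, the matrix $(R(x_i,x_j)^p)_{ij}$ has spectrum in $[1/2,2]$, and the integral operator of $R^p$ on $L^2(\mu)$ has norm at most $1/n$.*

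*(b) For all nonempty $S$, $\|X_S\|\le C\big(\sqrt d+\sqrt{|S|\log(en/|S|)}\big)$.*

*Moreover, $\mathbb E\|X\|\le C\sqrt n$.*

We work on this event from now on. Part (a) gives $\mathbf K\succeq cI$. It also shows that if $g$ has norm at most $L$ in the RKHS of $\sum_{j\ge p_0}\theta_jR^j$, with $\theta_j\ge0$, then
$$\|g\|_{L^2}^2+\|g\|_X^2\le\frac{3L^2}n\sum_j\theta_j.\tag{2}$$

Call a function *negligible* if it equals $r_0+r_1$ with
$$\|r_0\|_{\mathcal H}=o(\sqrt n),\qquad \|r_1\|_{L^2}+\|r_1\|_X=o(1).$$
We can always arrange that $r_1(X)=0$. To do so, move the minimum norm interpolant of $r_1(X)$ for the kernel $R^{p_0}$ into $r_0$. Its norm is $o(\sqrt n)$ by Lemma 1(a), and its $L^2$ norm is $o(1)$ by (2). Affine functions $c_0+z\cdot x$ with $|c_0|+|z|\le C$ are negligible, since their $\mathcal H$-norm is $O(\sqrt d)$.

Next we introduce a class of functions that describes displaced neurons. For $v\ne0$ and $u=v/|v|$, let
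$$\psi_{w,b,v}(x)=\frac{((w+v)\cdot x+b)_+-(w\cdot x+b)_+}{|v|}=\int_0^{u\cdot x}\mathbf 1\{w\cdot x+b+|v|r>0\}\,dr.\tag{3}$$
Fix $C_1$ with $n/\sqrt\tau\le n^{C_1}$. Let $\mathcal G$ consist of the functions $\int\psi\,d\nu$, where $\nu$ is a signed measure such that:

- its total variation is at most one;
- the $w$-marginal of $|\nu|$ is a point mass at zero plus a measure whose density with respect to $N(0,I/d)$ has $L^2$ norm at most $n^{C_1}$.

The class $\mathcal G$ is convex and symmetric, and it contains the unit ball of $\|\cdot\|_{\mathcal V}$.

**Lemma 2.** *(a) Uniformly over $F\in\mathcal G$ and $T\ge2$,*
$$\|F\|_{L^4}+\|F\|_X\le C,\qquad\|F\mathbf 1_{|F|>T}\|_X\le C\sqrt{\log T}/T+o(1).$$

*(b) For $\xi\sim N(0,I_n)$, $\ \mathbb E_\xi\sup_{F\in\mathcal G}\xi\cdot F(X)\le C\sqrt{nd}$.*

*(c) With the supremum taken over $f=g+MF$, where $\|g\|_{\mathcal H}\le L$ and $F\in\mathcal G$,*
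$$\mathbb E_X\sup_f\Big|\frac1n\sum_i|f(x_i)|-\|f\|_{L^1}\Big|\le C\Big(\frac L{\sqrt n}+M\sqrt{\frac dn}\Big).$$

Let $\pi$ be the prior of one pair $(w,b)$, and let $\phi_j=((w_j\cdot x_i+b_j)_+)_{i\le n}$.

**Lemma 3.** *Fix $\delta>0$ and suppose $m'/n\to\infty$. With $\pi^{\otimes m'}$-probability at least $1-e^{-c_\delta m'}$,*
$$\frac1{m'}\sum_{j\le m'}\phi_j\phi_j^\top\succeq(1-\delta)\mathbf K .$$

**Reduction to one neuron.** Let $W=(w_j,b_j)_{j\le m}$ and $\Phi=m^{-1/2}(\phi_1,\dots,\phi_m)$, and define
$$\mathcal E(W)=\min_a\Big\{\frac{|a|^2}2+\frac{|y-\Phi a|^2}{2\tau}\Big\},\qquad \mathcal D(W)=\frac12\log\frac{\det(\Phi\Phi^\top+\tau I)}{\det(\mathbf K+\tau I)} .$$
Integrating out the Gaussian output weights shows that the posterior of $W$ is
$$Q=Z^{-1}e^{-\mathcal E-\mathcal D}\,\pi^{\otimes m}.$$
The posterior mean of $a$ given $W$ is the minimizer $\bar a(W)$ in $\mathcal E$.

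Let $\rho$ be the law of $(w,b)=(w_1,b_1)$ under $Q$, and put $A=\sqrt m\,\bar a_1(W)$. By exchangeability and the bound $\mathcal E\le|y|^2/2\tau$,
$$\bar f(x)=\mathbb E[A(w\cdot x+b)_+],\qquad\mathbb EA^2=\mathbb E_Q|\bar a|^2,\qquad|A|\le\sqrt{m/\tau}\,|y|.\tag{4}$$

Finally, set $|v|_*^2=v^\top(\mathbf K+\tau I)^{-1}v$. Then $|v|_*\le C|v|$ and $|g(X)|_*\le\|g\|_{\mathcal H}$, and
$$\mathcal L(h):=\min_g\mathcal L(g,h)=\tfrac12|y-h(X)|_*^2+\lambda\|h\|_{\mathcal V}.$$

The proof rests on two propositions. Their error terms are uniform over $|y|^2\le Cn$, and neither needs a lower bound on $\gamma$ unless stated.

**Proposition 1.** *If $\|h\|_{\mathcal V}=o((n/d)^{1/4})$ and $\mathcal L(h)\le Cn$, then*
$$m\,\mathrm{KL}(\rho\|\pi)+\frac12\mathbb EA^2+\frac1{2\tau}|y-\bar f(X)|^2\le\mathcal L(h)+o(n).$$

Taking $h=0$ gives
$$m\,\mathrm{KL}(\rho\|\pi)+\mathbb EA^2\le Cn.\tag{5}$$

**Proposition 2.** *(a) We can write $\bar f=g+F+r$, where $r$ is negligible, $F\in C(1+1/\gamma)\mathcal G$, and $\|g\|_{\mathcal H}^2\le\mathbb EA^2+o(n)$.*

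*(b) If $\gamma\ge c$, we can write $\bar f=g+h+r$, where $r$ is negligible and*
$$\tfrac12\|g\|_{\mathcal H}^2+\lambda\|h\|_{\mathcal V}\le m\,\mathrm{KL}(\rho\|\pi)+\tfrac12\mathbb EA^2+o(n).$$

In both parts we may absorb $r_0$ into $g$, which changes $\|g\|_{\mathcal H}^2$ by $o(n)$. So we may assume that $r(X)=0$ and $\|r\|_{L^2}=o(1)$.

**Proof of Theorem 1.** Since $\mathcal L(\hat h)\le\mathcal L(0)\le Cn$ and $\lambda\ge cn$, we have $\|\hat h\|_{\mathcal V}\le C$. Apply Proposition 1 to $\hat h$, and take $(g,h)$ from Proposition 2(b). Together they give
$$\mathcal L(g,h)\le\mathcal L(\hat g,\hat h)+o(n).$$
In particular $\|h\|_{\mathcal V}\le C$. Put $f=g+h-\hat g-\hat h$. The objective is the sum of a quadratic and a convex function, so
$$\frac12\|g-\hat g\|_{\mathcal H}^2+\frac1{2\tau}|f(X)|^2\le\mathcal L(g,h)-\mathcal L(\hat g,\hat h)=o(n).$$
Thus $\|f\|_X=o(1)$, and Lemma 2(c) gives $\|f\|_{L^1}=o(1)$.

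By (2), $g-\hat g$ is within $o(1)$ in $L^2$ of a polynomial $q$ of degree less than $p_0$. The function $h-\hat h$ is bounded in $L^4$ by Lemma 2(a). Hence $q$ is bounded in $L^1$, and therefore in $L^4$ by (B.2) and Hölder's inequality. So $q+h-\hat h$ is bounded in $L^4$ and tends to zero in $L^1$. It follows that it tends to zero in $L^2$, and so does $\bar f-\hat g-\hat h=f+r$.

All the events used depend only on $X$. ∎

**Proof of Corollary 1.** The displayed condition is the first-order condition for $h=0$ to minimize $\mathcal L(h)$. In that case $(g_y,0)$ minimizes (1). The supremum is at most $|\alpha|\,\|X\|\le Cn$. ∎

### A.1 Proof of Proposition 1

By the Gibbs variational principle, every law $Q'$ satisfies
$$\mathrm{KL}(Q\|\pi^{\otimes m})+\mathbb E_Q(\mathcal E+\mathcal D)=-\log Z\le\mathrm{KL}(Q'\|\pi^{\otimes m})+\mathbb E_{Q'}(\mathcal E+\mathcal D).\tag{6}$$
Fix a small $\delta>0$. Put $s=\|h\|_{\mathcal V}$ and $N=\lceil(1+s^2)/\delta\rceil$, so that $N\log n=o(n)$.

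**Step 1: a finite network close to $h$.** We first clip all biases in a representation of $h$ to $[-d^{1/4},d^{1/4}]$. This changes $\sigma_{u,\beta}(x)$ by at most $(|u\cdot x|-d^{1/4})_+$. For $S=\{i:|u\cdot x_i|>d^{1/4}\}$, Lemma 1(b) gives
$$d^{1/4}\sqrt{|S|}\le|X_Su|\le C\big(\sqrt d+\sqrt{|S|\log n}\big),$$
and hence $|X_Su|\le C\sqrt d$. Clipping therefore changes $h(X)$ by at most $Cs\sqrt d=o(\sqrt n)$.

Now sample $N$ neurons from the clipped representation, as in Maurey's argument [20]. Since $\|\sigma_{u,\beta}\|_X\le C$, we obtain
$$h_N=\frac sN\sum_{j\le N}\pm\sigma_{u_j,\beta_j},\qquad|\beta_j|\le d^{1/4},\qquad\|h_N-h\|_X^2\le C\delta .$$

**Step 2: planting.** Define $\theta$ by $dN\theta^2=\lambda s+\delta n$. Let $Q'$ be the prior with $(w_j,b_j)$ translated by $\theta(u_j,\beta_j)$ for $j\le N$. Then
$$\mathrm{KL}(Q'\|\pi^{\otimes m})\le\tfrac12(\lambda s+\delta n)(1+d^{-1/2}).$$
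Give these neurons the output weights $a_j=\pm\sqrt m\,s/(N\theta)$. Their cost is
$$\frac12\sum_{j\le N}a_j^2=\frac{\lambda^2s^2}{2(\lambda s+\delta n)}\le\frac{\lambda s}2.$$

By homogeneity of the ReLU, their combined output $\tilde h$ differs from $h_N$ by two terms. The first is a constant of size at most $sd^{1/4}=o(\sqrt n)$, so its $\mathcal H$-norm is $o(\sqrt n)$. The second comes from the Gaussian parts of the weights, and its root mean square at each $x$ is at most
$$Cs/\theta\le C(1+s^2)\sqrt{d/n}\,/\delta=o(1).$$
Hence $\mathbb E_{Q'}|\tilde h(X)-h(X)|_*^2\le C\delta n$.

We optimize the other $m-N$ output weights and apply Lemma 3 to the corresponding neurons. On the exceptional event we use $\mathcal E\le|y|^2/2\tau$. This yields
$$\mathbb E_{Q'}\mathcal E\le\frac{\lambda s}2+\frac{\mathbb E_{Q'}|y-\tilde h(X)|_*^2}{2(1-2\delta)}+o(1)\le\frac{\lambda s}2+\frac12|y-h(X)|_*^2+C\sqrt\delta\,n .$$

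The matrix $\Xi=m^{-1}\sum_{j\le N}\phi_j\phi_j^\top$ has rank at most $N$ and expected trace at most $n^C$. Conditioning on $\Xi$ and using concavity of $\log\det$,
$$2\,\mathbb E_{Q'}\mathcal D\le\mathbb E_{Q'}\log\frac{\det(\mathbf K+\tau I+\Xi)}{\det(\mathbf K+\tau I)}\le CN\log n=o(n).$$
Adding the three bounds in (6) gives
$$-\log Z\le\mathcal L(h)+C\sqrt\delta\,n.\tag{7}$$

**Step 3: removing the determinant.** We always have $\mathcal E\ge0$ and $\mathcal D\ge-Cn\log n$. By (7), the density of $Q$ with respect to the prior is thus at most $e^{Cn\log n}$. Lemma 3 and (A.1) then show that $\Phi\Phi^\top\succeq(1-\delta)\mathbf K$ outside an event of $Q$-probability at most $e^{-c_\delta m/2}$. Consequently $\mathbb E_Q\mathcal D\ge-C\delta n$, and
$$\mathrm{KL}(Q\|\pi^{\otimes m})+\mathbb E_Q\mathcal E\le\mathcal L(h)+C\sqrt\delta\,n .$$

Superadditivity of relative entropy with respect to a product measure gives $\mathrm{KL}(Q\|\pi^{\otimes m})\ge m\,\mathrm{KL}(\rho\|\pi)$. Jensen's inequality and (4) give
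$$\mathbb E_Q\mathcal E\ge\tfrac12\mathbb EA^2+|y-\bar f(X)|^2/2\tau .$$
Since $\delta$ is arbitrary, the proposition follows. ∎

### A.2 Proof of Proposition 2

**Step 1: coupling.** Talagrand's inequality [24] states that any law $\nu$ can be coupled with $N(0,I/d)$ at mean squared distance at most $(2/d)\,\mathrm{KL}(\nu\|N(0,I/d))$. Apply it to the law of $w$ given $b$. After enlarging the probability space, we have
$$w=w_0+V,\qquad w_0\sim N(0,I/d)\text{ independent of }b,\qquad\frac d2\mathbb E|V|^2\le\mathrm{KL}(\rho\|\pi).\tag{8}$$

Let $\ell(b)$ be the density of $b$ with respect to $N(0,1)$. Put $\eta=(n/m)^{1/4}$ and
$$B=\{|V|>\eta\}\cup\{\ell(b)>1+\eta\}.$$
For $\ell>1+\eta$ we have $\ell\log\ell-\ell+1\ge c\eta^2\ell$. Together with (5) and (8), this gives $\mathbb P(B)\le Cn/(m\eta^2)\to0$. The entropy inequality gives
$$\tfrac14\mathbb E\,b^2\mathbf 1_{|b|>T}\le\mathrm{KL}(\rho\|\pi)+\log\mathbb E_\pi\exp\big(\tfrac14b^2\mathbf 1_{|b|>T}\big)$$
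for every $T$, so $\mathbb E\,b^2\mathbf 1_B\to0$ as well.

Now split (4) as $\bar f=g+r+F$, where
$$g(x)=\mathbb E[A\mathbf 1_{B^c}(w_0\cdot x+b)_+],\qquad r(x)=\mathbb E[A\mathbf 1_B(w_0\cdot x+b)_+],\qquad F=\mathbb E[A|V|\,\psi_{w_0,b,V}].$$

**Step 2: the terms $g$ and $r$.** Recall that $x\mapsto\mathbb E[Y\zeta_x]$ has norm at most $(\mathbb EY^2)^{1/2}$ in the RKHS of the kernel $\mathbb E\,\zeta_x\zeta_{x'}$. Under $\pi$, the function $g$ has the coefficient $Y=\ell(b)\,\mathbb E[A\mathbf 1_{B^c}\mid w_0,b]$. This coefficient vanishes where $\ell>1+\eta$, so
$$\|g\|_{\mathcal H}^2\le(1+\eta)\,\mathbb EA^2\mathbf 1_{B^c}.\tag{9}$$

Expand $r=\sum_jr^{(j)}$ with $r^{(j)}(x)=\mathbb E[A\mathbf 1_Bc_j(b)H_j(w_0\cdot x)]$. We have $|c_0(b)|\le1+|b|$. Since the ReLU is 1-Lipschitz, we also have $\sum_jj\,c_j(b)^2\le1$.

The constant $r^{(0)}$ is $o(\sqrt n)$ by Cauchy–Schwarz. For $j\ge1$, let $Y_j$ be the projection of $A\mathbf 1_Bc_j(b)$ onto the $j$-th Wiener chaos of $w_0$. Hölder's inequality and hypercontractivity give
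$$\mathbb EY_j^2=\mathbb E[A\mathbf 1_Bc_j(b)Y_j]\le(\mathbb EA^2)^{1/2}\,\mathbb P(B)^{1/4}\,3^{j/2}(\mathbb EY_j^2)^{1/2}.$$
Thus $\|r^{(j)}\|_{\mathcal H}^2\le\mathbb EY_j^2/\kappa_j=o(n)$ for each fixed $j$.

The tail $\sum_{j>p}r^{(j)}$ has norm at most $C\sqrt n$ in the RKHS of $\sum_{j>p}\mathbb E[c_j(b)^2]R^j$, and these coefficients sum to at most $1/p$. By (2), its population and empirical norms are at most $C/\sqrt p$ for $p\ge p_0$. Letting $p\to\infty$ slowly shows that $r$ is negligible.

**Step 3: the size of $F$.** Let $d\omega=|A||V|\,d\mathbb P$. By (5) and (8), the total mass of $\omega$ is at most $C/\gamma$. By (4) and (8), the density of its $w_0$-marginal has $L^2$ norm at most
$$\sqrt{m/\tau}\,|y|\,(\mathbb E|V|^2)^{1/2}\le n^{C_1}.$$
Hence $F\in C(1+1/\gamma)\mathcal G$, which proves part (a).

For part (b), the measure $\omega$ has bounded mass, and it suffices to prove the following.

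**Claim.** *There is a function $h$ with $\|h\|_{\mathcal V}\le\omega(B)$ such that $F-h$ is negligible.*

Indeed, by (8),
$$\lambda\,\omega(B)\le\tfrac12\mathbb EA^2\mathbf 1_B+\tfrac{md}2\mathbb E|V|^2\le\tfrac12\mathbb EA^2\mathbf 1_B+m\,\mathrm{KL}(\rho\|\pi),$$
and adding half of (9) gives (b). We prove the claim in the next three steps.

**Step 4: smoothing.** By the density bound, events for $w_0$ of superpolynomially small Gaussian probability have vanishing $\omega$-mass. We use this twice.

First, truncating at $|w_0\cdot z|=\log d/\sqrt d$ gives
$$\sup_{|z|=1}\int(w_0\cdot z)^2\,d\omega=o(1).\tag{10}$$
Second, for every fixed small $s>0$,
$$\int\sup_{a\in\mathbb R}\mu\{x:|w_0\cdot x+a|\le s\}\,d\omega\le Cs+o(1).\tag{11}$$
To see this, take a $1/s$-Lipschitz function $\vartheta$ with $\mathbf 1_{[-2s,2s]}\le\vartheta\le\mathbf 1_{[-3s,3s]}$. The map $w\mapsto\mathbb E_x\vartheta(w\cdot x+a)$ is $C/s$-Lipschitz, with Gaussian mean at most $3s$. The map $w\mapsto(\mathbb E_x(w\cdot x)^2)^{1/2}$ is $C$-Lipschitz, with Gaussian mean at most one. Outside a set of measure $e^{-c_sd}$, the first is at most $4s$ for all $a\in s\mathbb Z\cap[-2/s,2/s]$, and the second is at most $2$. The first bound handles $|a|\le1/s$, and Chebyshev's inequality handles the remaining $a$.

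Fix a large $T$. Let $\chi$ rise linearly from $0$ to $1$ on $[0,T^{-2}]$ and be constant elsewhere. Let $[\cdot]_T$ denote clipping to $[-T,T]$. Put $u=V/|V|$ and
$$\Gamma(t,z)=\operatorname{sign}(A)\int_0^t\chi(z+b+|V|r)\,dr,\qquad F_1(x)=\int\Gamma\big([u\cdot x]_T,\ w_0\cdot x\big)\,d\omega .$$
Compare this with (3). In $L^1$, clipping costs at most $C/T$, and by (11) smoothing costs at most $2T(CT^{-2}+o(1))$. Hence $\|F-F_1\|_{L^1}\le C/T+o(1)$.

**Step 5: decoupling.** We now replace $x$ by an independent copy everywhere except in boundedly many directions. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $\int uu^\top d\omega$. Their sum is bounded. Fix a small $\delta>0$ and put $L_j=j\log(3j/\delta^2)$. Since $\sum_j1/L_j$ diverges, there is an index $j\le j_0(\delta)$ with
$$\lambda_{j+1}\le\delta^3/L_j .$$
Let $P$ project onto the top $j$ eigenvectors. For $\xi$ in the range of $P$, define
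$$G(\xi,x')=\int\Gamma\big([u\cdot\xi+P^\perp u\cdot x']_T,\ w_0\cdot x'\big)\,d\omega,\qquad\bar G(\xi)=\mathbb E_{x'\sim\mu}G(\xi,x').$$
Then $F_1(x)=G(Px,x)$ and $|G|\le CT$. The function $G$ is $C$-Lipschitz in $\xi$. By Cauchy–Schwarz and (10), its Lipschitz constant in $x'$ is at most $C\sqrt{\lambda_{j+1}}+T^3o(1)$.

With probability at least $1-C\delta^2$ we have $|Px|\le\sqrt j/\delta$. This ball has a $\delta$-net with at most $e^{L_j}$ points. By (B.1), for large $d$ the probability that $|G(\xi,x)-\bar G(\xi)|>\delta$ at some point of the net is at most
$$2\exp(L_j-cL_j/\delta)\le C\delta .$$
It follows that $\|F_1-\bar G(P\,\cdot)\|_{L^1}\le CT\delta$.

Take $\delta=T^{-2}$ and remove the clipping, at a further cost of $C/T$. We obtain $\|F-F_2\|_{L^1}\le C/T+o(1)$, where
$$F_2(x)=\int\mathbb E_{x'}\,\Gamma\big(Pu\cdot x+P^\perp u\cdot x',\ w_0\cdot x'\big)\,d\omega .$$

**Step 6: identifying the network.** View the integrand of $F_2$ as a function of $t=Pu\cdot x$. Up to sign, its derivative is a cumulative distribution function. So, up to sign and an additive constant, it is a probability mixture of the functions $(t+\beta)_+-\beta_+$. Each of these has variation norm at most $|Pu|\le1$, and the constant is at most $\mathbb E|P^\perp u\cdot x'|\le C$ in absolute value. The integral over $B$ is therefore a bounded constant plus a function $h$ with $\|h\|_{\mathcal V}\le\omega(B)$.

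On $B^c$ we have $|V|\le\eta$, and hence
$$|\Gamma(t,z)-\operatorname{sign}(A)\chi(z+b)\,t|\le\eta T^2t^2 .$$
The integral over $B^c$ is thus within $C\eta T^2=o(1)$ in $L^1$ of an affine function with bounded coefficients.

Letting $T\to\infty$ slowly, we find $\|F-h-c_0-z\cdot x\|_{L^1}=o(1)$ with $|c_0|+|z|\le C$. On the sphere, linear functions are multiples of neurons with bias $\sqrt d$. The difference is therefore a bounded constant plus an element of $C\mathcal G$. By Lemma 2(c), its empirical $L^1$ norm is $o(1)$. By Lemma 2(a), its population and empirical $L^2$ norms are then $o(1)$. Since $c_0+z\cdot x$ is negligible, the claim follows. ∎

## B Proofs of Theorems 2 and 3

Under (B.4), $|y|^2/n$ is bounded in probability. We may therefore assume that $|y|^2\le Cn$. All error terms below are understood in probability.

### B.1 Proof of Theorem 2

Split $K=K_{\le k}+K_{>k}$ according to spherical harmonic degree. Let $\Psi$ be the matrix of values at the inputs of an orthonormal basis of $\mathcal P_{\le k}$. We use the following facts from [7, 14], valid for $d^{k+\epsilon}\le n\le d^{k+1-\epsilon}$:
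$$\|\Psi^\top\Psi/n-I\|\to0,\qquad\|\mathbf K_{>k}-\kappa_{>k}I\|\to0 .$$
Moreover, the eigenvalues of $K$ are of order $d^{-l}$ in each degree $l\le k$, and are $O(d^{-k-1})$ in all higher degrees.

Let $\Pi$ project onto the range of $\Psi$, and let $\tau'=\tau+\kappa_{>k}$. The matrix $\mathbf K_{\le k}$ has the same range as $\Pi$, and its nonzero eigenvalues diverge. Hence
$$\big\|(\mathbf K+\tau I)^{-1}-(I-\Pi)/\tau'\big\|\to0.\tag{12}$$

**Step 1: uniform convergence.** Let $q$ range over the unit ball of $\mathcal P_{\le k}$, or over $\mathcal G$, or let $q$ be the label. We claim that the empirical mean of $qF$ converges to its expectation, uniformly over such $q$ and over $F\in\mathcal G$.

In each case $q$ has bounded population and empirical second moments, and
$$\big|qF-[q]_{T^2}[F]_T\big|\le|q||F|\mathbf 1_{|F|>T}+q^2/T .$$
By Lemma 2(a), the right side has small population and empirical mean for large $T$. For fixed $T$, write the clipped product as a difference of two squares and apply symmetrization and contraction. The Rademacher complexities involved are $O(\sqrt{d^k/n})$ and, by the proof of Lemma 2(c), $O(\sqrt{d/n})$. This proves the claim.

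Each row of $\Psi$ has squared norm $\dim\mathcal P_{\le k}=o(n)$. A second moment bound therefore shows that $\Psi^\top y/n$ is within $o(1)$ of the coefficient vector of $P_{\le k}f^\star$. Combining these facts with (12), we get, uniformly over $\|h\|_{\mathcal V}\le C$,
$$\frac{\tau'}n\mathcal L(h)=\frac12\|P_{>k}(f^\star-h)\|_{L^2}^2+t\|h\|_{\mathcal V}+(\text{a term independent of }h)+o(1).$$

**Step 2: the population problem.** Both $\hat h$ and the minimizers of the population objective have bounded variation norm. So $\hat h$ minimizes that objective up to $o(1)$. Its convex dual is
$$\max\big\{\langle e,f^\star\rangle-\tfrac12\|e\|_{L^2}^2:\ e\perp\mathcal P_{\le k},\ \operatorname{cor}(e)\le t\big\}.$$
The solution of the dual is $e_t$, and it equals the optimal residual $P_{>k}(f^\star-h)$. Strong convexity in the residual gives $P_{>k}(f^\star-\hat h)=e_t+o(1)$ in $L^2$.

**Step 3: the kernel part.** We have $\hat g=K(\cdot,X)\alpha$, where $\alpha=(\mathbf K+\tau I)^{-1}(y-\hat h(X))$ satisfies $|\alpha|^2\le Cn$. Therefore
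$$\|P_{>k}\hat g\|_{L^2}^2\le Cd^{-k-1}\alpha^\top\mathbf K_{>k}\alpha=o(1).$$
By (12),
$$(P_{\le k}\hat g)(X)=y-\hat h(X)-(\mathbf K_{>k}+\tau I)\alpha=\Pi(y-\hat h(X))+o(\sqrt n).$$
Step 1 now gives $P_{\le k}\hat g=P_{\le k}(f^\star-\hat h)+o(1)$. Thus $f^\star-\hat g-\hat h=e_t+o(1)$, and Theorem 1 proves the first statement. The same computation with labels $\varepsilon$ and $h=0$ shows that $\|g_\varepsilon\|_{L^2}\to0$.

If $t\ge t_*$, then $P_{>k}f^\star$ is feasible and so equals $e_t$. In general the feasible set contains zero, so
$$\|P_{>k}f^\star\|_{L^2}^2\ge\|e_t\|_{L^2}^2+\|P_{>k}f^\star-e_t\|_{L^2}^2 .$$
The last norm is at least $t_*-t$, because $\|\sigma_{u,\beta}\|_{L^2}\le1$. ∎

### B.2 Proof of Theorem 3

The assumptions give $|g^\star(X)+r^\star(X)|_*=o(\sqrt n)$ and $\lambda\|h^\star\|_{\mathcal V}=o(n)$. Hence $\mathcal L(h^\star)=\frac12|\varepsilon|_*^2+o(n)$.

Take $\bar f=g+F+r$ from Proposition 2(a), with $r(X)=0$, and let $v=y-\bar f(X)$. Proposition 1, applied to $h^\star$, yields
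$$\frac12\|g\|_{\mathcal H}^2+\frac{|v|^2}{2\tau}\le\frac12|\varepsilon|_*^2+o(n).\tag{13}$$

Let $\alpha=(\mathbf K+\tau I)^{-1}\varepsilon$. Given $X$, this vector is centered Gaussian with covariance at most $CI$. Thus $\alpha\cdot f^\star(X)=O(\sqrt n)$. By Gaussian comparison and Lemma 2(b),
$$|\alpha\cdot F(X)|=O\big((1+1/\gamma)\sqrt{nd}\big)=O\big(\sqrt{nd}+n\sqrt{n/m}\big)=o(n).$$
Since $g(X)+v=\varepsilon+f^\star(X)-F(X)$, we get $\alpha\cdot(g(X)+v)=|\varepsilon|_*^2+o(n)$. Expanding the squares and using (13),
$$\frac12\|g-g_\varepsilon\|_{\mathcal H}^2+\frac{|v-\tau\alpha|^2}{2\tau}=\frac12\|g\|_{\mathcal H}^2+\frac{|v|^2}{2\tau}-\alpha\cdot(g(X)+v)+\frac12|\varepsilon|_*^2\le o(n).$$

Because $g_\varepsilon(X)=\varepsilon-\tau\alpha$, we have $v-\tau\alpha=(f^\star+g_\varepsilon-\bar f)(X)$. So the function
$$f=(g-g_\varepsilon-g^\star)+(F-h^\star)$$
satisfies $\|f\|_X=o(1)$. Its first summand has $\mathcal H$-norm $o(\sqrt n)$, and its second lies in $o(\sqrt{n/d})\,\mathcal G$. Lemma 2(c) gives $\|f\|_{L^1}=o(1)$. Finally, $\bar f-f^\star-g_\varepsilon=f+r-r^\star$. ∎

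## C Technical lemmas

### C.1 Proof of Lemma 1

By (B.1), the variable $\sqrt d\,R(x,x')$ is uniformly sub-Gaussian for independent inputs. Hence $\max_{i\ne j}|R(x_i,x_j)|\le\log d/\sqrt d$ with probability tending to one, and $\mathbb ER^{2p}\le C_pd^{-p}$. For large $p_0$, part (a) follows from Gershgorin's theorem, the Hilbert–Schmidt bound and $|R|\le1$.

For a fixed unit vector $z$, the variable $|\sum_iz_ix_i|$ has mean at most $\sqrt d$. By (B.1), its $i$-th Doob martingale increment is conditionally sub-Gaussian with parameter $C|z_i|$. It therefore exceeds $\sqrt d+t$ with probability at most $e^{-ct^2}$. The unit vectors on all supports of size $s$ admit $1/2$-nets with at most $(5en/s)^s$ points in total. A union bound with $t=\sqrt d+C\sqrt{s\log(en/s)}$ gives (b). Integrating the tail for $s=n$ bounds $\mathbb E\|X\|$. ∎

### C.2 Proof of Lemma 2

(a) By (3), $|\psi_{w,b,v}(x)|\le|u\cdot x|$. Hence $\|F\|_{L^4}\le C$ and $|F(X_S)|\le\|X_S\|$. The set $S=\{i:|F(x_i)|>T\}$ has size at most $Cn/T^2$, and Lemma 1(b) finishes the proof.

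(b) Fix $w$, and let $Y(w,\xi)=\sup_{b,v}|\xi\cdot\psi_{w,b,v}(X)|$. By (3),
$$\psi_{w,b,v}(x_i)=\int_0^{u\cdot x_i}\mathbf 1\{r>t_i\}\,dr,\qquad t_i=-\frac{w\cdot x_i+b}{|v|}.$$
Clip each $t_i$ to $[-\sqrt d,\sqrt d]$ and round it to a grid of mesh $1/n$. This changes each value by at most $1/n$. The rounded vector is determined by the position of $(b,|v|)$ relative to $O(n^2\sqrt d)$ lines in the plane, so it takes at most $n^C$ values.

For each rounded vector, the contraction inequality bounds the expected supremum over $u$ by $2\,\mathbb E|X^\top\xi|\le2\sqrt{nd}$. This supremum is $\|X\|$-Lipschitz in $\xi$. With $q=\log n$, Gaussian concentration gives
$$(\mathbb E_\xi Y(w,\xi)^q)^{1/q}\le C\big(\sqrt{nd}+\|X\|\sqrt{\log n}\big)\quad\text{for every }w.$$

A density with $L^1$ norm at most one and $L^2$ norm at most $n^{C_1}$ has $L^{q/(q-1)}$ norm at most $e^{2C_1}$. By Hölder's inequality,
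$$\sup_{F\in\mathcal G}\xi\cdot F(X)\le Y(0,\xi)+C\big(\mathbb E_{w\sim N(0,I/d)}Y(w,\xi)^q\big)^{1/q}.$$
Its expectation over $\xi$ is therefore at most $C(\sqrt{nd}+\|X\|\sqrt{\log n})$, for every $X$. On the event of Lemma 1 this is at most $C\sqrt{nd}$.

(c) Since $\mathbb E\|X\|\le C\sqrt n$, the last bound shows that $\mathcal G$ has Rademacher complexity at most $C\sqrt{d/n}$. The $\mathcal H$-ball of radius $L$ has Rademacher complexity at most $L/\sqrt n$. Now apply symmetrization and contraction. ∎

### C.3 Proof of Lemma 3

We follow the small-ball approach of [11]. Let $\alpha^\top\mathbf K\alpha=1$, so that $|\alpha|\le C$. Write
$$\alpha\cdot\phi=\sum_pc_p(b)\,U_p(w),\qquad U_p(w)=\sum_i\alpha_iH_p(w\cdot x_i).$$
Then $\mathbb EU_p^2\le1/\kappa_p$ for all $p$, and $\mathbb EU_p^2\le C$ for $p\ge p_0$ by Lemma 1(a). The terms of degree above $p\ge p_0$ therefore have total second moment at most $C/p$. By hypercontractivity, the sum of the remaining terms has fourth moment at most $C_p$.

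So $(\alpha\cdot\phi)^2$ is uniformly integrable, uniformly in $\alpha$ and $d$. Choose $T=T(\delta)$ such that
$$\mathbb E\min\{(\alpha\cdot\phi)^2,T\}\ge1-\delta/2\quad\text{for all such }\alpha.$$

The sets $\{\phi:(\alpha\cdot\phi)^2>t\}$ are unions of two half-spaces in $\mathbb R^n$, so they form a class of VC dimension $O(n)$. By the VC and bounded differences inequalities, their empirical and true probabilities differ by at most $\delta/(2T)$ uniformly, with probability at least $1-e^{-c_\delta m'}$. Integrating over $t\in[0,T]$ proves the lemma. ∎

### C.4 Normalized Gaussian inputs

Let $z\sim N(0,\Sigma)$ with $\|\Sigma\|=1$ and $\operatorname{tr}\Sigma=d$, and let $x=\sqrt d\,z/|z|$. By symmetry, $\mathbb Ex=0$.

The map $z\mapsto\sqrt d\,z/\max\{|z|,\sqrt d/2\}$ is 2-Lipschitz and equals $x$ with probability at least $1-e^{-cd}$. A 1-Lipschitz function oscillates by at most $2\sqrt d$ on the sphere. Gaussian concentration therefore gives (B.1).

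For (B.2), the even and odd parts of a polynomial are orthogonal, and on the sphere each coincides with a homogeneous polynomial $q$ of some degree $j\le p$. For such a polynomial, $q(x)=q(z)(\sqrt d/|z|)^j$. The variable $|z|/\sqrt d$ has bounded moments of every fixed positive or negative order for large $d$. For negative orders this follows from $\mathbb Ee^{-t|z|^2}\le(1+2t)^{-d/2}$. Hölder's inequality and Gaussian hypercontractivity now give
$$(\mathbb E\,q(x)^4)^{1/4}\le C_p(\mathbb E\,q(z)^8)^{1/8}\le C_p\,\mathbb E|q(z)|\le C_p(\mathbb E\,q(x)^2)^{1/2}.\qquad∎$$
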